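# Azéma martingales have the chaotic representation property if and only if β ≤ 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Émery proved in 1989 that the solution of $d[X]_t=dt+\beta X_{t-}dX_t$ has the chaotic representation property when $-2\le\beta\le0$. We settle all remaining values. The property holds for $\beta<-2$. For $\beta>0$ it holds up to the first zero of $X$ and fails immediately afterwards.

## 1. The problem and the results

The *Azéma martingale* with parameter $\beta\in\mathbb R$ and starting point $x$ is the càdlàg martingale satisfying
$$X_0=x,\qquad [X]_t=t+\beta\int_0^tX_{s-}\,dX_s. \tag{1}$$
Let $\mathbb P_x$ be its law and $(\mathcal F_t)$ its augmented natural filtration. Since $\langle X\rangle_t=t$, the iterated integrals
$$I_n(a)=\int_{0<t_1<\dots<t_n}a(t_1,\dots,t_n)\,dX_{t_1}\cdots dX_{t_n}$$
are isometries with mutually orthogonal ranges. Let $J_n$ be the projection onto the range of $I_n$, with $J_0=\mathbb E$, and let $\mathcal H$ be the Hilbert sum of these ranges. The *chaotic representation property* (CRP) means $\mathcal H=L^2(\mathcal F_\infty)$. The CRP on $[0,T]$ means $L^2(\mathcal F_T)\subset\mathcal H$.

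**Previous results.** For $\beta=0$ the CRP is the Wiener–Itô theorem. Émery [E1, Proposition 6] proved it for $-2\le\beta\le0$. Attal and Belton [AB] extended this to
$$d[X]_t=dt+(\alpha(t)+\beta(t)X_{t-})\,dX_t,$$
with $\alpha$ locally bounded and $\beta(t)\in[-2,0]$. Other sufficient conditions and multidimensional cases appear in [E3, E5]. A normal martingale with predictable but not chaotic representation was constructed in [E4].

Enriquez [En, §3] records the case $\beta\notin[-2,0]$ as "a challenging open question". To my knowledge, for $x=0$ it has not been decided for any such $\beta$.

**Theorem 1.** *Let $x\in\mathbb R$.*

*(a) If $\beta<-2$, the CRP holds.*

*(b) If $\beta>0$, then $\tau=\inf\{t\ge0:X_t=0\}$ is a.s. finite, and for every stopping time $S$,*
$$L^2(\mathcal F_S)\subset\mathcal H\iff S\le\tau\ \text{ a.s.}$$
*In particular, the CRP holds on $[0,T]$ if and only if $T\le\beta x^2/2$.*

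With Émery's theorem, this shows that **the CRP holds if and only if $\beta\le0$**. By translation, and by the Wiener and Poisson cases, the same criterion applies to every equation $d[X]=dt+(\alpha+\beta X_-)dX$ with constant coefficients.

The failure for $\beta>0$ is quantitative. Put
$$\hat f(\xi)=\int e^{-i\xi y}f(y)\,dy,\qquad \|f\|_*^2=\int|\hat f(\xi)|^2\,\frac{d\xi}{|\xi|}.$$

**Theorem 2.** *Let $\beta>0$ and $x=0$. Then $X_1$ has a bounded, continuous, positive density $p$. For all $f\in L^2(\mathbb R)$ and $n\ge0$,*
$$\int_0^\infty\|J_nf(X_t)\|^2\,dt\le 2p(0)^2\Big(1+\tfrac14\log(1+\beta)\Big)^{-n}\|f\|_*^2 .$$

**Method.** Our argument resembles the scheme that Dorogovtsev and Riabov [DR, Theorem 5.2] use for stopped Brownian motion. They remove the last stochastic integral and study its integrand through a change of measure and a path transformation. They then test completeness by Parseval's identity.

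Here removing the last integral gives a recursion for the *defect* in Parseval's identity. For $\beta<-2$, scaling turns the recursion into a difference equation, and a winding number forces the defect to vanish. For $\beta>0$, we use a reweighting and time reversal of another Azéma martingale. This shows that each removed integral strictly contracts $\|\cdot\|_*$.

## 2. Preliminaries

Assume $\beta\ne0$ and put $q=1+\beta$. All $L^2$ spaces are complex. Let $\Pi$ be the projection onto $\mathcal H^\perp$. It commutes with complex conjugation.

Equation (1) has a solution [M], which is unique in law ([E1, E2]; see also [P]). We use three standard consequences of uniqueness.

* The process is strong Markov. We denote its semigroup by $P_t$.
* For $c\ne0$, the process $(cX_{t/c^2})$ under $\mathbb P_x$ has law $\mathbb P_{cx}$.
* By the Jacod–Yor theorem [JY], every $F\in L^2(\mathcal F_\infty)$ equals $\mathbb EF+\int_0^\infty H_t\,dX_t$ for a square-integrable predictable $H$.

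For $f\in C^2$, Itô's formula takes the form [E1]
$$f(X_t)=f(x)+\int_0^tDf(X_{s-})\,dX_s+\int_0^tLf(X_s)\,ds, \tag{2}$$
where
$$Df(y)=\frac{f(qy)-f(y)}{\beta y},\qquad Lf(y)=\frac{f(qy)-f(y)-\beta yf'(y)}{\beta^2y^2},$$
extended by continuity at $0$.

By (1), at a jump time $X_t=qX_{t-}$ and $X_{t-}\neq0$. Also, the continuous martingale part of $X$ is carried by $\{X_-=0\}$. Since $\mathbb E\int1_A\,dt=\mathbb E\int1_A\,d[X]$ for predictable $A$, we obtain:

**(N)** *A predictable subset of $\{X_-\ne0\}$ that a.s. contains no jump time is $dt\otimes d\mathbb P$-null.*

Integration by parts in (1) gives
$$X_t^2=x^2-2t/\beta+(1+2/\beta)[X]_t. \tag{3}$$
Thus $X_t^2\ge x^2-2t/\beta$ whenever $\beta\notin[-2,0]$.

**Lemma 1.** *If $F=\mathbb EF+\int_0^\infty H_t\,dX_t$, then for $n\ge 0$ and $s\ge0$,*
$$\|J_{n+1}F\|^2=\int_0^\infty\|J_nH_t\|^2dt, \tag{4}$$
$$\|\Pi F\|^2=\|\Pi\,\mathbb E[F|\mathcal F_s]\|^2+\int_s^\infty\|\Pi H_t\|^2dt. \tag{5}$$

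*Proof.* Write $J_nH_t=I_n(a_t)$. Since $H_t$ is $\mathcal F_t$-measurable, $a_t$ is supported in $\{t_n<t\}$. For every kernel $c$ of order $n+1$,
$$\langle F,I_{n+1}(c)\rangle=\int\langle H_t,I_n(c(\cdot,t))\rangle\,dt=\int\langle a_t,c(\cdot,t)\rangle\,dt .$$
So $a_t(t_1,\dots,t_n)$ is the kernel of $J_{n+1}F$, which proves (4). Summing over $n$ and subtracting from the Itô isometry gives $\|\Pi F\|^2=\int_0^\infty\|\Pi H_t\|^2dt$. Applying this also to $\mathbb E[F|\mathcal F_s]$ gives (5). ∎

The next lemma is elementary and close to the Poisson-type cases of [E3]. I claim no novelty for it, or for the case $\beta<-2$, $x\ne0$, which it gives at once.

**Lemma 2.** *Let $S$ be a stopping time with $|\beta X_{t-}|\ge\delta>0$ for $0<t\le S$. Then $L^2(\mathcal F_S)\subset\mathcal H$.*

*Proof.* Let $\kappa(T)$ be the supremum of $\|\Pi F\|^2$ over $\mathcal F_{S\wedge T}$-measurable $F$ with $|F|\le1$. This function is nondecreasing and at most $1$.

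For such an $F$, choose its integrand $H$ to vanish after $S\wedge T$. Then $H_t$ is $\mathcal F_{S\wedge t}$-measurable. The martingale $\mathbb E[F|\mathcal F_t]$ has jumps $H\Delta X$ of modulus at most $2$, so (N) gives $|H|\le2/\delta$ a.e. By (5),
$$\kappa(T)\le4\delta^{-2}\int_0^T\kappa(t)\,dt.$$
Gronwall's lemma gives $\kappa=0$. Conclude by density, letting $T\to\infty$. ∎

## 3. Proof of Theorem 1(a)

Put $r=-q>1$ and $b=-\beta=r+1$. By (3), $X_t^2\ge x^2+2t/b$. If $x\ne0$, Lemma 2 applies with $S=\infty$. Assume from now on that $x=0$.

Since $L(y^{2k})$ is a multiple of $y^{2k-2}$, formula (2), localization and induction show that $X_t$ has all moments. For $\lambda\in\mathbb C$, define
$$e_{\lambda,+}(y)=|y|^\lambda,\qquad e_{\lambda,-}(y)=\operatorname{sgn}(y)|y|^\lambda .$$
Because $|X_1|\ge\sqrt{2/b}$, the $L^2$-valued maps $\lambda\mapsto e_{\lambda,\pm}(X_1)$ are entire and bounded on vertical strips. For $\epsilon=\pm$,
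$$De_{\lambda,\epsilon}=\frac{\epsilon r^\lambda-1}{\beta}\,e_{\lambda-1,-\epsilon},\qquad Le_{\lambda,\epsilon}=\frac{\psi_\epsilon(\lambda)}{\beta^2}\,e_{\lambda-2,\epsilon},\qquad \psi_\epsilon(\lambda)=\epsilon r^\lambda-1+b\lambda .$$

### Step 1. A difference equation for the defect

On the span of these functions, consider the bilinear forms
$$B_t(f,g)=\mathbb E[\Pi f(X_t)\cdot\Pi g(X_t)],\qquad B=B_1.$$
After time $1$ the process stays away from $0$. So (2) applies there, after a modification of $f$ near $0$. As $s\downarrow0$, it gives in $L^2$
$$f(X_{1+s})=f(X_1)+\int_1^{1+s}Df(X_{t-})\,dX_t+s\,Lf(X_1)+o(s).$$
Apply the polarized form of (5) to the sum of the first two terms. This yields
$$\frac{d}{dt}\Big|_{t=1+}B_t(f,g)=B(Lf,g)+B(f,Lg)+B(Df,Dg). \tag{6}$$

Take $f=e_{\lambda,\epsilon}$ and $g=e_{-\lambda,\epsilon}$. Scaling preserves $\mathbb P_0$ and $\mathcal H$, so $B_t(f,g)$ is constant in $t$. Define
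$$h_\epsilon(\lambda)=B(e_{\lambda-1,\epsilon},e_{-\lambda-1,\epsilon}).$$
These functions are entire and bounded on vertical strips. Since
$$(\epsilon r^\lambda-1)(\epsilon r^{-\lambda}-1)=-\psi_\epsilon(\lambda)-\psi_\epsilon(-\lambda),$$
equation (6) becomes
$$\psi_\epsilon(\lambda)\big[h_\epsilon(\lambda-1)-h_{-\epsilon}(\lambda)\big]+\psi_\epsilon(-\lambda)\big[h_\epsilon(\lambda+1)-h_{-\epsilon}(\lambda)\big]=0 .$$
With $k_\epsilon(\lambda)=h_\epsilon(\lambda+1)-h_{-\epsilon}(\lambda)$, this reads
$$\psi_\epsilon(-\lambda)\,k_\epsilon(\lambda)=\psi_\epsilon(\lambda)\,k_{-\epsilon}(\lambda-1). \tag{7}$$

### Step 2. The functions $k_\pm$ vanish

Factor $\psi_+(\lambda)=\lambda u(\lambda)$ and $\psi_-(\lambda)=(\lambda-1)w(\lambda)$, where
$$u(\lambda)=b+\int_0^{\log r}e^{\lambda s}ds,\qquad w(\lambda)=b-r\int_0^{\log r}e^{(\lambda-1)s}ds .$$
On $|\operatorname{Re}\lambda|\le\sigma$ we have $|u-b|\le r^\sigma\log r$ and $|w-b|\le r^\sigma(r-1)$. Hence $u$ and $w$ have positive real parts on this strip when $\sigma\in(0,1)$ is small. Both tend to $b$ there as $|\operatorname{Im}\lambda|\to\infty$.

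By (7), the product $K=k_+k_-$ satisfies
$$K(\lambda)=\Gamma(\lambda)K(\lambda-1),\qquad \Gamma(\lambda)=\frac{\lambda-1}{\lambda+1}\cdot\frac{u(\lambda)w(\lambda)}{u(-\lambda)w(-\lambda)} .$$
Along the upward line $\operatorname{Re}\lambda=\sigma$, the argument of the first factor changes by $-2\pi$. The argument of the second factor has total change $0$.

Suppose $K\not\equiv0$. Choose a small $\sigma$ such that $K$ has no zero with real part $\sigma$ or $\sigma-1$. The function
$$m(\theta)=\int_{\sigma-1}^{\sigma}\log|K(a+i\theta)|\,da$$
is continuous, bounded above, and smooth off a locally finite set. Off that set, the Cauchy–Riemann equations give
$$m'(\theta)=-\int_{\sigma-1}^\sigma\partial_a\arg K(a+i\theta)\,da.$$
Let $n(T)$ be the number of zeros of $K$ in $[\sigma-1,\sigma]+i[-T,T]$. For $T$ outside a locally finite set, the argument principle gives
$$2\pi n(T)=m'(T)-m'(-T)+\big[\arg\Gamma(\sigma+i\theta)\big]_{\theta=-T}^{\theta=T}.$$
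The last term tends to $-2\pi$. Therefore $\frac d{dT}\big(m(T)+m(-T)\big)\ge\pi$ for all large such $T$. This contradicts the upper bound on $m$.

Thus $K\equiv0$. One of the entire functions $k_\pm$ vanishes identically, and by (7) so does the other.

### Step 3. Functions of one $X_t$

We now have $h_\epsilon(\lambda+1)=h_{-\epsilon}(\lambda)$. So $h_\pm$ are $2$-periodic, hence bounded, hence equal to one common constant. This constant is $h_+(1)=B(1,e_{-2,+})=0$, because $\Pi1=0$. For real $\theta$ it follows that
$$\|\Pi e_{-1+i\theta,\epsilon}(X_1)\|^2=h_\epsilon(i\theta)=0 .$$

These variables are total in $L^2(\sigma(X_1))$. Indeed, suppose $g(X_1)$ is orthogonal to all of them. On each half-line, the finite measure $g(y)|y|^{-1}\mathbb P(X_1\in dy)$ then has zero Fourier transform in the variable $\log|y|$, so $g(X_1)=0$.

By scaling, $L^2(\sigma(X_t))\subset\mathcal H$ for every $t>0$.

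### Step 4. All functionals

Fix $s>0$, and let $\mathcal G_T$ be the completion of $\sigma(X_t:s\le t\le T)$. Let $F$ be $\mathcal G_T$-measurable with $|F|\le1$. By the Markov property,
$$F=g(X_s)+\int_s^TH_t\,dX_t$$
for some bounded $g$. As in Lemma 2, $|H|\le2/\sqrt{2bs}$ a.e. on $(s,T]$.

At every Lebesgue point of $t\mapsto H_t\in L^2$,
$$H_t=\lim_{\eta\downarrow0}\eta^{-1}\,\mathbb E[F(X_{t+\eta}-X_t)\mid\mathcal F_t].$$
So $H_t$ is $\mathcal G_t$-measurable, again by the Markov property.

Let $\kappa(T)$ be the supremum of $\|\Pi F\|^2$ over these $F$. Step 3 and (5) give $\kappa(T)\le\frac{2}{bs}\int_s^T\kappa(t)\,dt$, so $\kappa=0$. Letting $s\downarrow0$ and $T\uparrow\infty$ proves the CRP. ∎

## 4. Proof of Theorem 2

Now $\beta>0$, so $q>1$. Taylor's formula gives
$$Lf(y)=\beta^{-2}\int_1^q(q-v)f''(vy)\,dv. \tag{8}$$

### 4.1. Change of measure and time reversal

Let $Y$ be the Azéma martingale with parameter $-\beta/q\in(-1,0)$, run at speed $1/q$. Denote its laws by $\widetilde{\mathbb P}_y$ and its semigroup by $Q_t$. The drift operator in its Itô formula is
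$$\tilde Lg(y)=\beta^{-2}\int_{1/q}^1(qv-1)g''(vy)\,dv .$$
Integration by parts shows that $\tilde L$ is the formal adjoint of $L$.

Let $\mathcal B_R$ be the space of $g\in L^2(\mathbb R)$ with $\hat g$ supported in $[-R,R]$. The operator $\tilde L$ maps $\mathcal B_R$ boundedly into itself.

According to [En], the time-reversal relation between $X$ and $Y$ was conjectured by Parthasarathy and proved in an unpublished part of Phan's thesis. We prove the form that we need.

**Lemma 3.** *The operators $P_t$ and $Q_t$ are mutually adjoint contractions of $L^2(\mathbb R)$, and $Q_t=e^{t\tilde L}$ on $\mathcal B_R$.*

*Proof.* *The semigroup $Q_t$.* If $g\in\mathcal B_R$, then $g,g',g''$ are bounded by $C_R\|g\|_2$. Itô's formula gives $Q_tg=g+\int_0^tQ_s\tilde Lg\,ds$, and iteration gives $Q_tg=e^{t\tilde L}g$.

If also $g\in L^1$, the exponential series converges in $L^1$, by Bernstein's inequality $\|g''\|_1\le R^2\|g\|_1$. Since $\int\tilde Lg=0$, we get $\int Q_tg=\int g$.

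Apply this to all translates of the Fejér kernels. The measure $\int dy\,Q_t(y,\cdot)$ has convolution identically $1$ with each of these kernels. It is therefore translation bounded, and letting $R\to\infty$ shows that it is Lebesgue measure. So $Q_t$ is an $L^2$ contraction. By density of $\bigcup_R\mathcal B_R$,
$$\int f\,Q_th-\int fh=\int_0^t\!\!\int Lf\cdot Q_sh\,dy\,ds\qquad(f\in C_c^\infty,\ h\in L^2). \tag{9}$$

*The martingale problem for $L$ has a unique solution.* Suppose $Z$ is càdlàg, $Z_0=y$, and
$$M^f=f(Z)-f(y)-\int_0^\cdot Lf(Z_t)\,dt$$
is a martingale for all $f\in C_c^\infty$. Stop $Z$ when it leaves $[-R,R]$, where $R>|y|$. If $f\ge0$ vanishes on $[-qR,qR]$, then $Lf=0$ on $[-R,R]$. Testing with such $f$ shows that the stopped process is bounded by $qR$. Hence $M^f$ is a locally bounded local martingale for every polynomial $f$.

The identity $L(fg)-fLg-gLf=Df\,Dg$ gives $d\langle M^f,M^g\rangle=(Df\,Dg)(Z)\,dt$. In particular, $Z$ is a martingale with $\langle Z\rangle_t=t$, and $M^f-\int Df(Z_-)\,dZ$ has zero bracket. For $f(z)=z^2$ this says
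$$Z_t^2-y^2-t=(2+\beta)\int_0^tZ_{s-}\,dZ_s,$$
which is (1). Thus $Z$ has law $\mathbb P_y$.

*Time reversal.* Fix $T>0$ and a bounded probability density $g$. Under the probability measure
$$\mathbb Q=g(Y_T)\int dy\,\widetilde{\mathbb P}_y,$$
put $Z_t=Y_{(T-t)-}$ for $0\le t\le T$, with $Y_{0-}=Y_0$. Then $Z_0$ has density $g$.

Let $U$ be a bounded function of finitely many values of $Z$ up to time $s$. The Markov property of $Y$ at time $T-s$ gives a function $h$, with $|h|\le\|U\|_\infty Q_sg\in L^2$, such that
$$\mathbb E_{\mathbb Q}[Uf(Z_t)]=\int f\,Q_{t-s}h\qquad(s\le t\le T)$$
for all bounded $f$. By (9), $Z$ solves the martingale problem for $L$ on $[0,T]$.

Condition on $Z_0$ and continue the process after $T$ with law $\mathbb P_{Z_T}$. Uniqueness then gives
$$\int g\,P_Tf=\mathbb E_{\mathbb Q}f(Z_T)=\int f\,Q_Tg .$$
By monotone convergence this holds for all Borel $f,g\ge0$, which proves the lemma. ∎

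### 4.2. A strict contraction

For a measurable function $g$, we interpret $Dg$ as the difference quotient, defined a.e.

**Lemma 4.** *If $f\in L^2(\mathbb R)$, then $DP_tf\in L^2(\mathbb R)$ for a.e. $t$, and*
$$\Big(1+\tfrac14\log q\Big)\int_0^\infty\|DP_tf\|_*^2\,dt\le\|f\|_*^2 .$$

*Proof.* Put $\phi_t=\widehat{P_tf}$ and $\Phi_t(\xi)=\int_0^\xi\phi_t$. We treat positive frequencies; negative ones follow by reflection.

By Lemma 3, the projection of $P_tf$ on $\mathcal B_R$ evolves with the bounded generator $(\tilde L|_{\mathcal B_R})^*$. This generator is the compression of $L$ to $\mathcal B_R$. Taking Fourier transforms in (8), we get, in $L^2(0,R)$ for every $R$,
$$\partial_t\phi_t(\xi)=-\beta^{-2}\int_{\xi/q}^{\xi}(q\eta-\xi)\,\phi_t(\eta)\,d\eta .$$
For $0<\eta<\xi$, the number $(q\eta-\xi)_+$ is the length of $[\eta,q\eta]\cap[\xi,q\xi]$. Therefore
$$
\begin{aligned}
-\beta^2\frac d{dt}\int_0^R|\phi_t|^2
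&=\int_0^\infty\Big|\int_{\zeta/q}^{\zeta}\phi_t1_{(0,R)}\Big|^2d\zeta\\
&=\int_0^R|\Phi_t(\zeta)-\Phi_t(\zeta/q)|^2d\zeta+qR\int_{1/q}^1|\Phi_t(R)-\Phi_t(vR)|^2dv .
\end{aligned}\tag{10}
$$
The integral of the right side over $t\in(0,\infty)$ is thus at most $\beta^2\int_0^R|\hat f|^2$.

Letting $R\to\infty$ shows that
$$\gamma_t(\xi)=i\beta^{-1}\big(\Phi_t(\xi)-\Phi_t(\xi/q)\big)$$
belongs to $L^2(\mathbb R)$ for a.e. $t$. Moreover, $i\gamma_t'$ is the Fourier transform of $\beta^{-1}(P_tf(qy)-P_tf(y))$. Multiplication by $y$ corresponds to $i\,d/d\xi$, so the inverse transform of $\gamma_t$ equals $DP_tf$ a.e.

Now set
$$\omega_t(v)^2=\int_0^\infty|\Phi_t(R)-\Phi_t(vR)|^2\,\frac{dR}R .$$
Integrating (10) against $dt\,dR/R^2$ gives
$$\int_0^\infty\Big(\omega_t(1/q)^2+q\int_{1/q}^1\omega_t(v)^2dv\Big)dt\le\beta^2\int_0^\infty|\hat f(\xi)|^2\frac{d\xi}{\xi}. \tag{11}$$
The measure $dR/R$ is dilation invariant, so the triangle inequality gives
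$$\omega_t(1/q)^2\le2\omega_t(v)^2+2\omega_t(1/(qv))^2 .$$
Integrate this against $dv/v$ over $[1/q,1]$:
$$(\log q)\,\omega_t(1/q)^2\le4\int_{1/q}^1\omega_t(v)^2\frac{dv}v\le4q\int_{1/q}^1\omega_t(v)^2dv .$$
Insert this in (11), and use $\omega_t(1/q)^2=\beta^2\int_0^\infty|\gamma_t|^2\,d\xi/\xi$. ∎

### 4.3. The law of $X_1$

For the rest of Section 4, $x=0$.

**Lemma 5.** *The variable $X_1$ has an even, bounded, continuous, positive density $p$. Moreover, $\hat p\ge0$ and $\int\hat p=2\pi p(0)$.*

*Proof.* Let $\mu$ be the law of $X_1$. It is symmetric. Suppose $f\in C^2$ has bounded first and second derivatives. Take expectations in (2), use $X_t\overset d=\sqrt tX_1$, and differentiate at $t=1$:
$$\int Lf\,d\mu=\tfrac12\int yf'(y)\,\mu(dy). \tag{12}$$

First choose $f'(0)=0$ and $1_{[-qa,qa]}\le f''\le1_{[-2qa,2qa]}$. Then $Lf\ge\frac12 1_{[-a,a]}$ and $|f'|\le2qa$. Since $\mathbb E|X_1|\le1$, we get $\mu([-a,a])\le2qa$. In particular, $\mu(\{0\})=0$.

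Next let $f'$ range over $C_c^\infty(0,\infty)$. By Fubini's theorem, (12) says that $\mu$ has a density on $(0,\infty)$ given by
$$(1+\beta y^2/2)\,p(y)=\frac y\beta\int_{[y/q,y]}z^{-2}\mu(dz).$$
The preceding bound gives $p\le2q^3/\beta$. We can rewrite the equation as
$$(1+\beta y^2/2)\,p(y)=\mathbb E\,p(yV)\qquad(y>0),$$
where $V$ has probability density $1/(\beta v^2)$ on $[1/q,1]$.

Let $V_1,V_2,\dots$ be independent copies of $V$. Put $W_0=1$ and $W_n=V_1\cdots V_n$. For each $y>0$,
$$p(yW_n)\prod_{k=0}^{n-1}(1+\beta y^2W_k^2/2)^{-1}$$
is a bounded martingale. Since $\sum_k\mathbb EW_k^2<\infty$, the product has a positive limit. Hence $p(yW_n)$ converges a.s. By the Hewitt–Savage zero–one law, its limit is a constant $c(y)$.

Conditioning on $V_1$ gives $c(y)=c(z)$ for a.e. $z\in[y/q,y]$. These intervals overlap for nearby values of $y$, so $c$ is locally constant, hence constant. By symmetry,
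$$p(y)=c\;\mathbb E\prod_{k\ge0}(1+\beta y^2W_k^2/2)^{-1}$$
is a density of $\mu$ on $\mathbb R$. It is bounded, continuous and positive.

Each factor is the characteristic function of a Laplace distribution, so $p$ is positive definite. Bochner's theorem and Fourier inversion give the remaining claims. ∎

### 4.4. Iterating over the last integral

The following representation is the first step of a Krylov–Veretennikov expansion [VK].

**Lemma 6.** *Let $f\in L^2(\mathbb R)$ and $T>0$. The predictable integrand of $f(X_T)$ satisfies $H_t=(DP_{T-t}f)(X_t)$ a.s., for a.e. $t<T$.*

*Proof.* First take $f\in C_c$. By scaling, $P_tf(y)=\mathbb E_1f(yX_{t/y^2})$ for $y\ne0$. Since $X$ is $L^2$-continuous, this is jointly continuous in $t\ge0$ and $y\ne0$.

Let $M$ be the càdlàg version of $\mathbb E[f(X_T)|\mathcal F_t]$. It equals $P_{T-t}f(X_t)$ at rational times $t<T$. At a jump time of $X$, both $X_{t-}$ and $X_t$ are nonzero. Continuity therefore gives
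$$\Delta M_t=(DP_{T-t}f)(X_{t-})\,\Delta X_t .$$
Also $\Delta M=H\Delta X$. The claim follows from (N), since $X_{t-}=X_t\ne0$ a.s. for each $t>0$.

For general $f$, choose $f_k\in C_c$ converging to $f$ in $L^2(\mathbb R)$. By Lemma 5, $f_k(X_T)\to f(X_T)$ in $L^2$, so the integrands converge in $L^2(dt\otimes d\mathbb P)$. By Lemmas 3 and 5, $(DP_{T-t}f_k)(X_t)\to(DP_{T-t}f)(X_t)$ in probability for each $t\in(0,T)$. This identifies the limit. ∎

Put $A_n(f)=\int_0^\infty\|J_nf(X_t)\|^2dt$. Lemma 6, formula (4) and Tonelli's theorem give
$$A_{n+1}(f)=\int_0^\infty A_n(DP_sf)\,ds. \tag{13}$$

It remains to bound $A_0$. By Plancherel's theorem and scaling,
$$\mathbb Ef(X_t)=\frac1{2\pi}\int t^{-1/2}\hat f(\xi/\sqrt t)\,\hat p(\xi)\,d\xi .$$
For $\xi\ne0$ we have $\int_0^\infty|\hat f(\xi/\sqrt t)|^2dt/t\le2\|f\|_*^2$. Minkowski's inequality and Lemma 5 therefore give
$$A_0(f)\le2p(0)^2\|f\|_*^2 .$$
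Theorem 2 follows by induction from (13) and Lemma 4. ∎

## 5. Proof of Theorem 1(b)

**Failure from the origin.** Let $x=0$. Choose $0\ne g\in\mathcal B_1$ and put $f_N(y)=e^{iNy}g(y)$. Then $\|f_N\|_*^2=O(1/N)$. Summing Theorem 2 over $n$ gives
$$\int_0^1\|(1-\Pi)f_N(X_t)\|^2dt=O(1/N).$$
On the other hand, $\int_0^1\|f_N(X_t)\|^2dt$ is a positive constant independent of $N$. So $\Pi f_N(X_t)\ne0$ for some $N$ and some $t\le1$.

Each $J_n$ preserves $\mathcal F_1$-measurability. Hence, under $\mathbb P_0$, there is a functional $G$ of the path on $[0,1]$ with
$$\|G\|=1,\qquad G\perp\mathcal H .$$

**The first zero.** Let $x>0$; negative $x$ follows by symmetry, and $\tau=0$ if $x=0$. Jumps multiply $X$ by $q>1$, so $X$ stays positive before $\tau$.

For $R>x$, put $\rho=\tau\wedge\inf\{t:X_t\ge R\}$. The process stopped at $\rho$ lies in $[0,qR]$. Optional stopping gives $\mathbb E\rho\le q^2R^2$ and $\mathbb P(\rho<\tau)\le x/R$. Hence $\tau<\infty$ a.s.

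**The case $S\le\tau$.** The times $\tau_\delta=\inf\{t:|X_t|\le\delta\}$ increase to $\tau$ as $\delta\downarrow0$, because $X_{t-}=0$ implies $X_t=0$. Every $F\in L^2(\mathcal F_\tau)$ is therefore the $L^2$ limit of
$$\mathbb EF+\int_0^{\tau_\delta}H_t\,dX_t .$$
These variables lie in $\mathcal H$ by Lemma 2. Thus $L^2(\mathcal F_S)\subset L^2(\mathcal F_\tau)\subset\mathcal H$.

**The case $\mathbb P(S>\tau)>0$.** The process $X'=X_{\tau+\cdot}$ has law $\mathbb P_0$ and is independent of $\mathcal F_\tau$. For $\delta>0$, set
$$G_\delta=G\big((X'_{\delta t}/\sqrt\delta)_{t\le1}\big),\qquad F_\delta=1_{\{S>\tau\}}G_\delta .$$
By scaling, $G_\delta$ is orthogonal to the constants and to all iterated integrals of $X'$.

Consider an iterated integral of $X$ whose kernel is a product of step functions; such integrals, with the constants, are total in $\mathcal H$. Splitting at $\tau$ writes it as a finite sum. Each term is an $\mathcal F_\tau$-measurable factor times an iterated integral of $X'$, possibly of order zero, whose kernel depends only on $\tau$. Conditioning on $\mathcal F_\tau$ gives
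$$F_\delta\perp\mathcal H,\qquad \|F_\delta\|^2=\mathbb P(S>\tau).$$

The variable $F'_\delta=F_\delta1_{\{S\ge\tau+\delta\}}$ is $\mathcal F_S$-measurable. Since the law of $G_\delta$ does not depend on $\delta$,
$$\|F_\delta-F'_\delta\|^2=\mathbb E\big[|G_\delta|^2;\ \tau<S<\tau+\delta\big]\longrightarrow0 .$$
So $F'_\delta\notin\mathcal H$ for small $\delta$.

**Deterministic horizons.** It remains to show that the essential infimum of $\tau$ is $\beta x^2/2$. Formula (3) gives $\tau\ge\beta x^2/2$.

For the reverse bound, let $x\neq0$ and $t_0<\beta x^2/2$. On $[0,t_0]$, $|X|$ is bounded below by a positive constant. So $[X]$ is purely discontinuous there, and the jump counting process $\int(\beta X_-)^{-2}d[X]$ has bounded intensity. With positive probability there is no jump up to $t_0$, and on that event (3) gives $X_{t_0}^2=x^2-2t_0/\beta$.

Conditionally on that event, $\tau-t_0$ has the law of $(x^2-2t_0/\beta)\,\tau$ under $\mathbb P_1$. Letting $t_0\uparrow\beta x^2/2$ shows that $\mathbb P_x(\tau<T)>0$ for every $T>\beta x^2/2$. ∎
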